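\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\AInn}{\overline{\operatorname{Inn}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ct}{\operatorname{Ct}}
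\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\II}{{\rm II}}
\newcommand{\III}{{\rm III}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\begin{document}

\title[Connes' invariant $\chi$ of a tensor product]{Connes' invariant $\chi$ of a tensor product\\ of $\II_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether Connes' invariant $\chi$ satisfies a product formula. We prove that a tensor product of centrally trivial automorphisms of $\II_1$ factors is centrally trivial, so that $\chi(M) \times \chi(N)$ always embeds in $\chi(M \ovt N)$. This embedding is not surjective in general. When $M$ and $N$ are not McDuff, it is surjective if and only if one of them is full, and otherwise its cokernel is uncountable. We also construct an example with uncountable cokernel in which $\chi(M)$ is trivial. On the other hand, tensoring with the hyperfinite factor never changes $\chi$.
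\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection*{Introduction}
Throughout this paper, $\II_1$ factors have separable predual. An automorphism $\theta$ of a $\II_1$ factor $M$ is \emph{centrally trivial} if $\|\theta(x_n)-x_n\|_2 \to 0$ for every central sequence $(x_n)$ of $M$. These automorphisms form a group $\Ct(M)$. In \cite{Co75a}, Connes introduced the abelian group
$$\chi(M)=\bigl(\Ct(M) \cap \AInn(M)\bigr)/\Inn(M),$$
where $\AInn(M)$ is the group of approximately inner automorphisms. This invariant is the basis of his construction of a $\II_1$ factor that is not anti-isomorphic to itself, and of Jones' construction of a $\II_1$ factor that has antiautomorphisms but no involutory one \cite{Jo79}. Popa computed it for certain inductive limits of subfactors with spectral gap \cite{Po09}, and Chen, Jones and Penneys extended it to a braided tensor category \cite{CJP21}.

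We consider the product formula for this invariant: does $(\alpha,\beta) \mapsto \alpha \otimes \beta$ induce an isomorphism from $\chi(M) \times \chi(N)$ onto $\chi(M \ovt N)$? Connes showed that $\alpha \otimes \beta$ is approximately inner if and only if both $\alpha$ and $\beta$ are \cite[Corollary 3.3]{Co75b}. When one of the factors is full, his spectral gap theorem \cite[Theorem 2.1]{Co75b} places all central sequences of $M \ovt N$ in the other factor, and the formula follows. For general factors there is no such description of the central sequences of $M \ovt N$, so it is not even clear that the map is defined. To our knowledge, neither its existence nor its surjectivity has been decided. We settle both points, beginning with existence.

\begin{letterthm} \label{main tensor}
Let $M$ and $N$ be $\II_1$ factors, $\alpha \in \Aut(M)$ and $\beta \in \Aut(N)$. Then $\alpha \otimes \beta$ is centrally trivial if and only if $\alpha$ and $\beta$ are centrally trivial. Consequently, the tensor product induces an injective homomorphism
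$$\iota_{M,N} : \chi(M) \times \chi(N) \to \chi(M \ovt N).$$
\end{letterthm}

In particular, triviality of $\chi$ passes to tensor factors. Our second theorem says that the product formula is false. For factors that are not McDuff, it holds only in the case covered by Connes' spectral gap theorem.

\begin{letterthm} \label{main nonMcDuff}
Let $M$ and $N$ be $\II_1$ factors that are not McDuff. The following are equivalent:
\begin{itemize}
\item [$(\rm i)$] $\iota_{M,N}$ is an isomorphism.
\item [$(\rm ii)$] The cokernel of $\iota_{M,N}$ is countable.
\item [$(\rm iii)$] $M$ or $N$ is full.
\end{itemize}
\end{letterthm}

One might still expect that a factor with trivial invariant contributes nothing to the invariant of a tensor product. This is also false.

\begin{letterthm} \label{main example}
There exist $\II_1$ factors $M$ and $N$ such that $\chi(M)$ is trivial and the embedding $\chi(N) \to \chi(M \ovt N)$ has uncountable cokernel.
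\end{letterthm}

The hyperfinite $\II_1$ factor $R$ cannot play the role of $M$ in Theorem \ref{main example}.

\begin{lettercor} \label{main cor}
For every $\II_1$ factor $N$, the map $\beta \mapsto \id \otimes \beta$ induces an isomorphism $\chi(N) \cong \chi(R \ovt N)$. In particular, both factors in Theorem \ref{main example} can be chosen to be McDuff.
\end{lettercor}

We do not know whether $\chi(M \ovt N)$ can be nontrivial when $\chi(M)$ and $\chi(N)$ are both trivial.

The closest earlier work on central sequences in general tensor products is \cite{Ma17}, where Marrakchi studies the McDuff property of $M \ovt N$ by means of local characterizations obtained from maximality arguments. We instead turn an element of $M \ovt N$ into a random element of $M$ and truncate it using a fourth moment estimate. Random signs and the same truncation are used by Ando and Goldbring \cite{AG26} to prove that fullness is preserved under ultraproducts. The new elements of $\chi(M \ovt N)$ are infinite products of inner automorphisms, and a Baire category argument shows that most of them do not split. The factors of Theorem \ref{main example} are crossed products whose central sequences are located by a spectral gap, in the manner of \cite{Jo81}. The triviality of $\chi(M)$ comes from concentration of measure on the discrete cube, in the transportation form that goes back to Marton \cite{Mar86}.

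\tableofcontents

\section{Preliminaries}

\subsection*{Basic notations}
Let $M$ be a $\II_1$ factor. We write $\tau$ for its trace, $\|x\|_p=\tau(|x|^p)^{1/p}$, $\cU(M)$ for its unitary group and $\Ball(M)$ for its unit ball in the operator norm. A \emph{symmetry} is a self-adjoint unitary. The trace preserving conditional expectation onto a von Neumann subalgebra $B$ is denoted by $\rE_B$, and $\E$ denotes the expectation of a random variable. Recall that $\rE_{B' \cap M}(x)$ lies in the $\|\cdot\|_2$-closed convex hull of $\{uxu^* \mid u \in \cU(B)\}$.

If $h \in M$ is self-adjoint and $f : \R \to \R$ is $L$-Lipschitz, then
\begin{equation} \label{lipschitz}
\|[f(h),\xi]\|_2 \leq L \|[h,\xi]\|_2 \quad \text{for all } \xi \in \rL^2(M).
\end{equation}
This follows from the spectral theorem for the commuting operators of left and right multiplication by $h$.

\subsection*{Central sequences}
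A bounded sequence $(x_n)$ in $M$ is \emph{central} if $\|[x_n,y]\|_2 \to 0$ for all $y \in M$. Fix a $\|\cdot\|_2$-dense sequence $(y_j)_{j \geq 1}$ in $\Ball(M)$. For $k \geq 1$ and $\theta \in \Aut(M)$, put
$$V_k=\{x \in \Ball(M) \mid \|[x,y_j]\|_2 \leq 1/k \text{ for all } j \leq k\}, \qquad \gamma_k(\theta)=\sup_{x \in V_k}\|\theta(x)-x\|_2.$$
Then $\theta$ is centrally trivial if and only if $\gamma_k(\theta) \to 0$.

The factor $M$ is \emph{full} if all its central sequences are asymptotically scalar, and it is \emph{McDuff} if $M \cong R \ovt M$. We will use three classical results.
\begin{itemize}
\item If $M$ is not full, it has a central sequence of projections of trace $1/2$ \cite{Di69}.
\item If $M$ is not McDuff, then $\|[x_n,x_n']\|_2 \to 0$ for all central sequences $(x_n)$ and $(x_n')$ \cite{McD69}. Equivalently, $\sup_{x,x' \in V_k}\|[x,x']\|_2 \to 0$.
\item If $M$ is full, there are a finite set $F \subset \cU(M)$ and $\kappa>0$ such that $\|x-\tau(x)\|_2^2 \leq \kappa \sum_{y \in F}\|[x,y]\|_2^2$ for all $x \in M$ \cite[Theorem 2.1]{Co75b}.
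\end{itemize}

\subsection*{Automorphism groups}
The group $\cU(M)$ is Polish for the norm $\|\cdot\|_2$, and $\Aut(M)$ is Polish for pointwise $\|\cdot\|_2$-convergence. An automorphism $\theta$ is inner as soon as there is a nonzero $w \in M$ with $\theta(x)w=wx$ for all $x \in M$. By taking slices, we see that if $\alpha \otimes \beta=\Ad(w)$ on $M \ovt N$, then $\alpha$ and $\beta$ are inner, and therefore $w=u \otimes v$ for some $u \in \cU(M)$ and $v \in \cU(N)$.

The next two lemmas are standard. For arguments of the first kind, see \cite{Po09}.

\begin{lem} \label{gap lemma}
Let $P$ be a $\II_1$ factor and $B \subset P$ a von Neumann subalgebra. Suppose that there are a finite set $F \subset P$ and $\kappa>0$ such that $\|x-\rE_B(x)\|_2^2 \leq \kappa \sum_{y \in F}\|[x,y]\|_2^2$ for all $x \in P$. Then for every $\theta \in \AInn(P)$, there are $v \in \cU(P)$ and $b_n \in \cU(B)$ such that $\Ad(b_n) \to \Ad(v^*) \circ \theta$.
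\end{lem}
\begin{proof}
For $u \in \cU(P)$, write $\rE_B(u)=b|\rE_B(u)|$ with $b \in \cU(B)$. Then
$$\|u-b\|_2^2=2-2\|\rE_B(u)\|_1 \leq 2-2\|\rE_B(u)\|_2^2=2\|u-\rE_B(u)\|_2^2.$$
Suppose that $\Ad(u_n) \to \theta$. Since $\|[u_n^*u_m,y]\|_2=\|u_myu_m^*-u_nyu_n^*\|_2$, after passing to a subsequence we find $b_n' \in \cU(B)$ with $\|u_n^*u_{n+1}-b_n'\|_2 \leq 2^{-n}$. Put $b_n=b_1' \cdots b_{n-1}'$. Then $(u_nb_n^*)$ is a Cauchy sequence in $\cU(P)$, and we let $v$ be its limit.
\end{proof}

\begin{lem} \label{matrix lemma}
Let $P$ be a $\II_1$ factor, $\theta \in \Aut(P)$ and $B=\M_d(\C) \otimes B_0$ a unital von Neumann subalgebra of $P$. If there is a nonzero $w \in P$ such that $\theta(x)w=wx$ for all $x \in B_0$, then there is a nonzero $w' \in P$ such that $\theta(x)w'=w'x$ for all $x \in B$.
\end{lem}
\begin{proof}
Let $(e_{ij})$ be matrix units of $\M_d(\C)$. Choose $p,q$ with $\theta(e_{pp})we_{qq} \neq 0$ and take $w'=\sum_i \theta(e_{ip})we_{qi}$.
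\end{proof}

\section{Proof of Theorem \ref{main tensor}}

The following inequality is uniform in the automorphism $\theta$. This uniformity will be needed for Theorem \ref{main nonMcDuff}.

\begin{prop} \label{transfer}
Let $M$ and $N$ be $\II_1$ factors, $\theta \in \Aut(M)$, $k \geq 1$ and $L>0$. For every self-adjoint $x \in \Ball(M \ovt N)$, we have
$$\|(\theta \otimes \id)(x)-x\|_2 \leq \frac{1}{L}+L\gamma_k(\theta)+2k\Bigl(\sum_{j \leq k}\|[x,y_j \otimes 1]\|_2^2\Bigr)^{1/2}.$$
\end{prop}
\begin{proof}
Choose an orthonormal basis $(e_i)_{i \geq 1}$ of $\rL^2(N)$ consisting of self-adjoint elements of $N$. Then $x=\sum_i x_i \otimes e_i$ in $\rL^2(M \ovt N)$, where the elements $x_i=(\id \otimes \tau)(x(1 \otimes e_i))$ of $M$ are self-adjoint. For all $y \in M$, we have $\sum_i \|x_iy\|_2^2=\|x(y \otimes 1)\|_2^2 \leq \|y\|_2^2$. Hence $\sum_i x_i^2 \leq 1$.

Fix $r \geq 1$ and put $h=\sum_{i \leq r}\varepsilon_i x_i$, where the $\varepsilon_i$ are independent uniform signs. Since $|\tau(x_ix_jx_ix_j)| \leq \tau(x_i^2x_j^2)$, expanding $h^4$ gives
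$$\E\,\tau(h^4) \leq 3\,\tau\Bigl(\Bigl(\sum_{i \leq r}x_i^2\Bigr)^2\Bigr) \leq 3.$$
Let $h'=f(h)$, where $f(t)=\max(-L,\min(t,L))$. As $|t-f(t)| \leq t^2/(4L)$, we get
\begin{equation} \label{truncation}
\bigl(\E\|h-h'\|_2^2\bigr)^{1/2} \leq \frac{1}{2L}.
\end{equation}
Put $\Delta=(\sum_{j \leq k}\|[h,y_j]\|_2^2)^{1/2}$. If $\Delta \leq L/k$, then $h'/L \in V_k$ by \eqref{lipschitz}, so that $\|\theta(h')-h'\|_2 \leq L\gamma_k(\theta)$. Otherwise, $\|\theta(h')-h'\|_2 \leq 2L \leq 2k\Delta$. In both cases,
$$\|\theta(h)-h\|_2 \leq 2\|h-h'\|_2+L\gamma_k(\theta)+2k\Delta.$$
By the orthogonality of the signs, we have
$$\E\|\theta(h)-h\|_2^2=\sum_{i \leq r}\|\theta(x_i)-x_i\|_2^2 \quad \text{and} \quad \E\,\Delta^2 \leq \sum_{j \leq k}\|[x,y_j \otimes 1]\|_2^2.$$
We conclude by applying Minkowski's inequality and \eqref{truncation}, and letting $r \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main tensor}]
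Suppose that $\alpha \in \Ct(M)$, and let $(x_n)$ be a central sequence of self-adjoint contractions in $M \ovt N$. By Proposition \ref{transfer},
$$\limsup_n \|(\alpha \otimes \id)(x_n)-x_n\|_2 \leq \frac1L+L\gamma_k(\alpha).$$
Letting $k \to \infty$ and then $L \to \infty$, we see that the left hand side vanishes. Every central sequence is a linear combination of such sequences, so $\alpha \otimes \id$ is centrally trivial. If also $\beta \in \Ct(N)$, the same holds for $\id \otimes \beta$, hence for $\alpha \otimes \beta$. The converse holds because the central sequences of $M$ and of $N$ are central in $M \ovt N$.

A tensor product of approximately inner automorphisms is approximately inner. Therefore $\iota_{M,N}$ is well defined. It is injective because $\alpha \otimes \beta$ is inner only when $\alpha$ and $\beta$ are.
\end{proof}

\begin{rem}
Theorem \ref{main tensor} does not extend to type $\III$ factors, for which central triviality is tested on centralizing sequences. Let $(R_\lambda,\varphi)$ be the Powers factor with its product state. The modular automorphism $\sigma_t^\varphi$ is centrally trivial. However, the matrix units in the $n$-th position give a centralizing sequence $e_{12}^{(n)} \otimes e_{21}^{(n)}$ in $R_\lambda \ovt R_\lambda$, which $\sigma_t^\varphi \otimes \id$ multiplies by $\lambda^{\pm \mathrm{i}t}$.
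\end{rem}

\begin{proof}[Proof of Corollary \ref{main cor}]
By Theorem \ref{main tensor}, we only have to prove surjectivity. Let $\theta$ be a centrally trivial, approximately inner automorphism of $P=R \ovt N$. Write $R$ as an infinite tensor product of copies of $\M_2(\C)$. For a sufficiently far tail $R_0 \subset R$, we have $\|\theta(u)-u\|_2 \leq 1/2$ for all $u \in \cU(R_0)$. The element $w$ of minimal $\|\cdot\|_2$-norm in the closed convex hull of $\{\theta(u)u^* \mid u \in \cU(R_0)\}$ is then nonzero and satisfies $\theta(x)w=wx$ for all $x \in R_0$.

By Lemma \ref{matrix lemma} and polar decomposition, we may assume that $w$ is a partial isometry and that this relation holds for all $x \in R$. Then $w^*w \in N$ and $ww^* \in \theta(N)$. Since $N$ and $\theta(N)$ are $\II_1$ factors, we can cut $w$ so that $1/\tau(w^*w)$ is an integer and add up translates of $w$ by their matrix units. This gives a unitary with the same intertwining property. Hence, modulo $\Inn(P)$, we have $\theta=\id \otimes \beta$. The automorphism $\beta$ is centrally trivial, and it is approximately inner by \cite[Corollary 3.3]{Co75b}.

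The last assertion follows by tensoring both factors of Theorem \ref{main example} with $R$.
\end{proof}

\section{Proof of Theorem \ref{main nonMcDuff}}

We first give a criterion for the failure of the product formula, which will also be used for Theorem \ref{main example}. Given commuting symmetries $(z_n)$ and a finite set $S \subset \N$, we write $z_S=\prod_{n \in S}z_n$.

\begin{prop} \label{criterion}
Let $M$ and $N$ be $\II_1$ factors and $P=M \ovt N$. Suppose that there is a sequence $(z_n)$ of commuting symmetries in $P$ with the following properties:
\begin{itemize}
\item [$(\rm a)$] $\sum_n \|[z_n,y]\|_2<\infty$ for all $y$ in a set that generates $P$.
\item [$(\rm b)$] For every central sequence $(x_k)$ in $P$,
$$\lim_k \, \sup \bigl\{\|[z_S,x_k]\|_2 \mid S \subset [k,\infty) \text{ finite}\bigr\}=0.$$
\item [$(\rm c)$] $\limsup_n \, \sup\{|\tau(z_n(u \otimes v))| \mid u \in \cU(M), \ v \in \cU(N)\}<1$.
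\end{itemize}
Then the cokernel of $\iota_{M,N}$ is uncountable.
\end{prop}
\begin{proof}
Let $K$ be the compact group of all subsets of $\N$ under symmetric difference. The elements $y$ satisfying $(\rm a)$ form a dense $*$-subalgebra of $P$. Hence the limit
$$\theta_S(y)=\lim_r \Ad(z_{S \cap [1,r]})(y)$$
exists for every $y \in P$, uniformly in $S \in K$. We have $\theta_S \circ \theta_{S'}=\theta_{S \triangle S'}$. Thus $S \mapsto \theta_S$ is a continuous homomorphism from $K$ to $\AInn(P)$.

We check that $\theta_S$ is centrally trivial. Let $(x_m)$ be a central sequence and suppose that $\limsup_m \|\theta_S(x_m)-x_m\|_2>\varepsilon>0$. For every $k$, the automorphism $\theta_{S \cap [k,\infty)}$ differs from $\theta_S$ by an inner automorphism, so it satisfies the same inequality. We can therefore find $m_k \geq k$ and a finite set $S_k \subset [k,\infty)$ with $\|[z_{S_k},x_{m_k}]\|_2>\varepsilon$. This contradicts $(\rm b)$.

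Now consider
$$\mathcal G=\{(S,w,\alpha,\beta) \mid \theta_S=\Ad(w) \circ (\alpha \otimes \beta)\}.$$
It is a closed subgroup of the Polish group $K \times \bigl(\cU(P) \rtimes (\Aut(M) \times \Aut(N))\bigr)$. Suppose that the cokernel of $\iota_{M,N}$ is countable. Then the image of the projection $\mathcal G \to K$ is an analytic subgroup of countable index, so it is not meager. By Pettis' theorem and the open mapping theorem for Polish groups \cite[Section 1.2]{BK96}, the projection is open.

Since $\{n\} \to \emptyset$ in $K$, for all large $n$ we can write $\Ad(z_n)=\Ad(w_n) \circ (\alpha_n \otimes \beta_n)$ with $\|w_n-1\|_2 \to 0$. Then $\alpha_n \otimes \beta_n=\Ad(w_n^*z_n)$, and hence $w_n^*z_n=u_n \otimes v_n$ for some unitaries $u_n \in M$ and $v_n \in N$. This gives $\tau(z_n(u_n^* \otimes v_n^*))=\tau(w_n) \to 1$, in contradiction with $(\rm c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main nonMcDuff}]
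Put $P=M \ovt N$. The implication $(\rm i) \Rightarrow (\rm ii)$ is clear.

$(\rm iii) \Rightarrow (\rm i)$. Say that $M$ is full. Expanding in an orthonormal basis of $\rL^2(N)$, we see from Connes' spectral gap inequality that $N \subset P$ satisfies the hypothesis of Lemma \ref{gap lemma}. Hence every element of $\chi(P)$ is represented by $\id \otimes \beta$ for some $\beta \in \AInn(N)$, and $\beta$ is necessarily centrally trivial.

$(\rm ii) \Rightarrow (\rm iii)$. Suppose that neither factor is full. There are commuting projections $p_n \in M$ such that $\tau(p_n) \to 1/2$ and $\|[p_n,y_j]\|_2 \leq 2^{-n}$ for $j \leq n$. Indeed, once $p_1,\dots,p_{n-1}$ are chosen, a sufficiently central projection of trace $1/2$ is as close as we like to a projection that commutes with them.

Let $A_k$ be the von Neumann algebra generated by $\{p_n \mid n \geq k\}$. The expectation $\rE_{A_k' \cap M}$ is the infinite product of the commuting expectations $\frac12(\id+\Ad(1-2p_n))$ for $n \geq k$. Therefore, for $u \in \cU(A_k)$ and $j \leq k$,
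$$\|[u,y_j]\|_2 \leq 2\|y_j-\rE_{A_k' \cap M}(y_j)\|_2 \leq 2\sum_{n \geq k}\|[p_n,y_j]\|_2 \leq 2^{2-k}.$$
So for fixed $m$ and all large $k$, we have $\cU(A_k) \subset V_m$, and hence
$$\sup_{u \in \cU(A_k)}\gamma_m(\Ad(u)) \leq \eta_m:=\sup_{x,x' \in V_m}\|[x,x']\|_2.$$
Let $(x_k)$ be a central sequence of self-adjoint contractions in $P$. Proposition \ref{transfer} gives
$$\limsup_k \sup_{u \in \cU(A_k)}\|[u \otimes 1,x_k]\|_2 \leq \frac1L+L\eta_m$$
for all $m$ and $L$. Since $M$ is not McDuff, $\eta_m \to 0$. It follows that
$$\|x_k-\rE_{(A_k \otimes 1)' \cap P}(x_k)\|_2 \to 0,$$
and by linearity this holds for every central sequence $(x_k)$ of $P$.

Construct projections $q_n \in N$ and subalgebras $B_k \subset N$ in the same way. The expectations onto the commutants of $A_k \otimes 1$ and $1 \otimes B_k$ commute, so every central sequence $(x_k)$ of $P$ satisfies
\begin{equation} \label{joint commutant}
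\|x_k-\rE_{(A_k \ovt B_k)' \cap P}(x_k)\|_2 \to 0.
\end{equation}

We apply Proposition \ref{criterion} to $z_n=1-2p_n \otimes q_n$. Condition $(\rm a)$ holds by the choice of the projections. Condition $(\rm b)$ follows from \eqref{joint commutant}, since $z_S \in A_k \ovt B_k$ when $S \subset [k,\infty)$. Finally, view $z_n \in \rL^2(M) \otimes \rL^2(N)$ as a Hilbert--Schmidt operator. Its operator norm bounds the supremum in $(\rm c)$. In the orthonormal families obtained by normalizing $(p_n,1-p_n)$ and $(q_n,1-q_n)$, its matrix tends to
$$\frac12\begin{pmatrix}-1&1\\1&1\end{pmatrix},$$
which has norm $1/\sqrt2$. So $(\rm c)$ holds, and the cokernel of $\iota_{M,N}$ is uncountable.
\end{proof}

\section{Proof of Theorem \ref{main example}}

\subsection*{The two factors}
Let $I$ be the disjoint union of finite sets $I_k$, $k \geq 1$, with $|I_k|=n_k=3^k$. Let $G$ be the group of finite subsets of $I$ under symmetric difference. For $T \in G$, define
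$$\ell(T)=\sum_k n_k^{-3/5}|T \cap I_k| \quad \text{and} \quad \ell'(T)=\sum_k n_k^{-1/5}|T \cap I_k|.$$

Equip $\widehat G=\{\pm1\}^I$ with the product probability measure for which the coordinates in $I_k$ have mean $\exp(-n_k^{-3/5})$. Then $\int \omega(T)\,\mathrm{d}\omega=e^{-\ell(T)}$ for all $T \in G$. Let $Y=\widehat G \times \{\pm1\}$, with the uniform measure on the second factor, and let $s \in \rL^\infty(Y)$ be the second coordinate. The group $G$ acts on $Y$ by $T(\omega,\varepsilon)=(\omega,\omega(T)\varepsilon)$. We extend this action to a trace preserving action $\sigma$ on the tracial free product $Q=\rL^\infty(Y) * \rL(\F_2)$, by letting $G$ act trivially on $\rL(\F_2)$. Thus $\sigma$ fixes $\rL^\infty(\widehat G)$ and $\rL(\F_2)$ pointwise, and
$$\tau(s\,\sigma_T(s))=e^{-\ell(T)}.$$
Define $Q'$, its action of $G$ and $s' \in Q'$ in the same way, with $\ell'$ in place of $\ell$.

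Finally, let $X=\{\pm1\}^I$ with the uniform measure, on which $G$ acts freely and ergodically by changing signs. Put $A=\rL^\infty(X)$ and let $a_i \in A$, $i \in I$, be the coordinates. Our factors are
$$M=(A \ovt Q) \rtimes G \quad \text{and} \quad N=Q' \rtimes G,$$
where the first action is diagonal. We denote their canonical unitaries by $u_T \in M$ and $c_T \in N$, and we write $c_i=c_{\{i\}}$. Put $B=A \rtimes G \subset M$ and $C=\rL(G) \subset N$.

The conjugation representation of $\F_2=\langle g_1,g_2 \rangle$ on $\rL^2(Q) \ominus \C$ is the sum of a multiple of the regular representation and of the representation on $\ell^2(\F_2 \setminus \{e\})$, whose stabilizers are cyclic. Hence it has spectral gap. The subalgebra $B$ commutes with $\F_2$, and multiplication identifies $\rL^2(Q) \otimes \rL^2(B)$ with $\rL^2(M)$. So there is $\kappa>0$ such that
\begin{equation} \label{gap M}
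\|x-\rE_B(x)\|_2^2 \leq \kappa\bigl(\|[x,g_1]\|_2^2+\|[x,g_2]\|_2^2\bigr) \quad \text{for all } x \in M.
\end{equation}
Moreover, for $x=\sum_T x_Tu_T \in B$ with $x_T \in A$, we have
\begin{equation} \label{energy}
\tau(x^*sxs)=\sum_T e^{-\ell(T)}\|x_T\|_2^2, \qquad \|[x,s]\|_2^2=2\sum_T(1-e^{-\ell(T)})\|x_T\|_2^2.
\end{equation}
The same statements hold for $C \subset N$, with $s'$ and $\ell'$. In particular, the center of $M$ lies in the factor $B$, and the center of $N$ lies in $C \cap \{s'\}'=\C$. Thus $M$ and $N$ are $\II_1$ factors. Theorem \ref{main example} follows from Propositions \ref{large cokernel} and \ref{trivial chi} below.

\subsection*{The invariant of the tensor product}
We need an estimate for functions of low degree on a discrete cube.

\begin{lem} \label{low degree}
Let $J \subset I$ be finite and $d \geq 0$. Let $\xi \in \rL^2(A \ovt C)$ belong to the closed span of the subspaces $A \otimes c_S$ with $|S \cap J| \leq d$. Then
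$$\Bigl\|\xi \sum_{i \in J}a_i \otimes c_i\Bigr\|_2 \leq 2\sqrt{|J|(d+1)}\,\|\xi\|_2.$$
\end{lem}
\begin{proof}
Write $\xi=\sum_S \xi_S \otimes c_S$. The product is $\eta^++\eta^-$, where the coefficients of $c_S$ are
$$\eta^+_S=\sum_{i \in S \cap J}a_i\xi_{S \setminus \{i\}} \quad \text{and} \quad \eta^-_S=\sum_{i \in J \setminus S}a_i\xi_{S \cup \{i\}}.$$
The first sum has at most $d+1$ nonzero terms, and each coefficient of $\xi$ occurs in at most $|J|$ such sums. The second has at most $|J|$ terms, and each nonzero coefficient of $\xi$ occurs in at most $d$ such sums. The Cauchy--Schwarz inequality gives $\|\eta^\pm\|_2^2 \leq |J|(d+1)\|\xi\|_2^2$.
\end{proof}

\begin{prop} \label{large cokernel}
The cokernel of $\iota_{M,N}$ is uncountable.
\end{prop}
\begin{proof}
In the abelian algebra $A \ovt C$, define
$$h_k=n_k^{-1/2}\sum_{i \in I_k}a_i \otimes c_i, \qquad z_k=\operatorname{sign}(h_k), \qquad w_k=\max\bigl(-1,\min(n_k^{1/20}h_k,1)\bigr).$$
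Since $n_k$ is odd, $z_k$ is a symmetry. The elements $a_i \otimes c_i$ are independent uniform signs, so $n_k^{1/2}h_k$ takes each odd value with probability at most $n_k^{-1/2}$. The event $|h_k|<n_k^{-1/20}$ therefore has probability at most $2n_k^{-1/20}$, and
\begin{equation} \label{smoothing}
\|z_k-w_k\|_2 \leq 2n_k^{-1/40}.
\end{equation}
We verify the three conditions of Proposition \ref{criterion}.

$(\rm a)$. The symmetry $z_k$ commutes with $A \ovt Q \subset M$, and with a given $u_T$ for all large $k$. It also commutes with the subalgebras $C$, $\rL^\infty(\widehat G)$ and $\rL(\F_2)$ of $N$. The only remaining generator is $1 \otimes s'$. We have $\|[h_k,1 \otimes s']\|_2^2 \leq 2n_k^{-1/5}$ by the analogue of \eqref{energy} for $N$. Then \eqref{lipschitz} and \eqref{smoothing} give
$$\|[z_k,1 \otimes s']\|_2 \leq 4n_k^{-1/40}+2n_k^{-1/20},$$
which is summable.

$(\rm b)$. Let $\mathcal K \subset \rL^2(B \ovt C)$ be the closed span of the subspaces $Au_T \otimes c_S$ with $\ell(T) \leq 1$ and $\ell'(S) \leq 1$. Take $\xi \in \mathcal K$ and write $\xi=\sum_T \xi_T(u_T \otimes 1)$ with $\xi_T \in \rL^2(A \ovt C)$. Then
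$$[h_k,\xi]=2n_k^{-1/2}\sum_T \xi_T\Bigl(\sum_{i \in T \cap I_k}a_i \otimes c_i\Bigr)(u_T \otimes 1).$$
The terms indexed by $T$ are orthogonal. Lemma \ref{low degree} applies to each nonzero term with $|J| \leq n_k^{3/5}$ and $d=n_k^{1/5}$. We get $\|[h_k,\xi]\|_2 \leq 6n_k^{-1/10}\|\xi\|_2$, and hence, by \eqref{lipschitz},
\begin{equation} \label{K estimate}
\|[w_k,\xi]\|_2 \leq 6n_k^{-1/20}\|\xi\|_2 \quad \text{for all } \xi \in \mathcal K.
\end{equation}

Let $(x_k)$ be a central sequence in $\Ball(M \ovt N)$, and let $\xi_k$ be the orthogonal projection of $x_k$ onto $\mathcal K$. The inequality \eqref{gap M}, the identities \eqref{energy} and their analogues for $N$ remain valid after tensoring with a Hilbert space. The spectral gaps give $\|x_k-\rE_{B \ovt C}(x_k)\|_2 \to 0$, and asymptotic commutation with $s$ and $s'$ then gives $\|x_k-\xi_k\|_2 \to 0$. For a finite set $S \subset [k,\infty)$, we compare $z_S$ with the contraction $\prod_{j \in S}w_j$. By \eqref{smoothing} and \eqref{K estimate},
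$$\|[z_S,x_k]\|_2 \leq 4\sum_{j \geq k}n_j^{-1/40}+2\|x_k-\xi_k\|_2+6\sum_{j \geq k}n_j^{-1/20}.$$
The right hand side does not depend on $S$ and tends to $0$.

$(\rm c)$. Since $z_k$ is a function of the $a_i \otimes c_i$, we can write $z_k=\sum_{S \subset I_k}\lambda_S\,a_S \otimes c_S$, where $a_S=\prod_{i \in S}a_i$ and $\sum_S \lambda_S^2=1$. Both $(a_S)$ and $(c_S)$ are orthonormal, so $|\tau(z_k(u \otimes v))| \leq \max_S|\lambda_S|$ for all unitaries $u$ and $v$. By symmetry, $\lambda_{\{i\}}=n_k^{-1/2}\|h_k\|_1$ for every $i \in I_k$. H\"older's inequality gives
$$1 \geq \|h_k\|_1^2 \geq \|h_k\|_2^6/\|h_k\|_4^4 \geq 1/3.$$
Thus each $\lambda_{\{i\}}^2$ is at most $1/3$, while their sum is at least $1/3$. It follows that $\max_S \lambda_S^2 \leq 2/3$.
\end{proof}

\subsection*{The invariant of $M$}
The form of concentration that we need says that a function with few values on a cube can be resampled by moving points only slightly.

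\begin{lem} \label{transport}
Let $J$ be a finite set and $(t_i)_{i \in J}$ positive numbers. Equip $\Omega=\{\pm1\}^J$ with the uniform measure $\mu$ and the metric $\rho(x,y)=\sum_{i \,:\, x_i \neq y_i}t_i$. Let $\Phi$ be a function on $\Omega$ with at most $m$ values. There is a random permutation $\pi$ of $\Omega$ such that, if $x$ is uniform and independent of $\pi$, then $\Phi(x)$ and $\Phi(\pi x)$ are independent and
$$\E\,\rho(x,\pi x) \leq \Bigl(m\sum_{i \in J}t_i^2\Bigr)^{1/2}.$$
\end{lem}
\begin{proof}
Put $t=(\sum_i t_i^2)^{1/2}$. By the Poincar\'e inequality on the cube, a $1$-Lipschitz function $\psi : \Omega \to \R$ has variance at most $t^2/4$. So if $\mu_E$ is the uniform measure on a nonempty set $E \subset \Omega$, then $|\mu_E(\psi)-\mu(\psi)| \leq \frac t2\mu(E)^{-1/2}$. By Kantorovich duality, any two measures $\mu_E$ and $\mu_{E'}$ have a coupling with mean distance at most $\frac t2(\mu(E)^{-1/2}+\mu(E')^{-1/2})$.

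Average these couplings with the weights $\mu(E)\mu(E')$, where $E$ and $E'$ run over the level sets of $\Phi$. We get a coupling of $\mu$ with itself under which the two values of $\Phi$ are independent. Its mean distance is at most $t\sum_E \mu(E)^{1/2} \leq t\sqrt m$. By Birkhoff's theorem, this coupling is the law of $(x,\pi x)$ for some random permutation $\pi$.
\end{proof}

\begin{prop} \label{trivial chi}
The group $\chi(M)$ is trivial.
\end{prop}
\begin{proof}
Let $A_k \subset A$ and $B_k \subset B$ be the subalgebras generated by the $a_i$, respectively by the $a_i$ and $u_{\{i\}}$, for $i \in \bigcup_{j \geq k}I_j$. Then $B=\M_{d_k}(\C) \otimes B_k$ with $d_k=2^{n_1+\dots+n_{k-1}}$, and $A_k$ is maximal abelian in $B_k$.

Let $\theta \in \Ct(M) \cap \AInn(M)$. By \eqref{gap M} and Lemma \ref{gap lemma}, we may assume that
\begin{equation} \label{form}
\theta=\lim_n \Ad(b_n) \quad \text{with } b_n \in \cU(B).
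\end{equation}
In particular, $\theta(B)=B$. Composing $\theta$ with $\Ad(b)$ for some $b \in \cU(B)$ preserves both \eqref{form} and central triviality, and we will do so freely.

The factor $M$ is generated by $B$, by $s$, and by two subalgebras that commute with $B$. Hence a central sequence of $B$ that asymptotically commutes with $s$ is central in $M$. So for every $\varepsilon>0$, there are $k_0 \geq 1$ and $\delta>0$ such that $\|\theta(u)-u\|_2 \leq \varepsilon$ whenever $u \in \cU(B_{k_0})$ and $\|[u,s]\|_2^2 \leq \delta$. It follows that
\begin{equation} \label{ct inequality}
\|\theta(u)-u\|_2^2 \leq \varepsilon^2+\frac4\delta\|[u,s]\|_2^2 \quad \text{for all } u \in \cU(B_{k_0}).
\end{equation}

\emph{Step 1: we may assume that $\theta$ is the identity on $A$.} Apply \eqref{ct inequality} with $\varepsilon=1/2$ to the unitaries of $A_{k_0}$, which commute with $s$. Taking the element of minimal norm in the closed convex hull of the $\theta(u)u^*$, we find a nonzero $w \in B$ with $\theta(a)w=wa$ for all $a \in A_{k_0}$.

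Let $D$ be the commutant of $\{\operatorname{diag}(\theta(a),a) \mid a \in A_{k_0}\}$ in $\M_2(B)$. Its corner $e_{22}De_{22}$ is $\M_{d_{k_0}}(\C) \otimes A_{k_0}$, and its corner $e_{11}De_{11}$ is the image of this algebra under $\theta$. For $u_T \in B_{k_0}$, the unitaries $\operatorname{diag}(\theta(u_T),u_T)$ normalize $D$, commute with $e_{11}$ and $e_{22}$, and act ergodically on the center of each corner. Since $0 \neq we_{12} \in D$, both $e_{11}$ and $e_{22}$ have central support $1$ in $D$. Each of them is therefore a sum of $d_{k_0}$ abelian projections of central support $1$, so they are equivalent in $D$. In other words, $w$ can be chosen unitary.

After composing with $\Ad(w^*)$, the automorphism $\theta$ is the identity on $A_{k_0}$. It then restricts to an automorphism of the type I algebra $A_{k_0}' \cap B=\M_{d_{k_0}}(\C) \otimes A_{k_0}$ that fixes its center pointwise. This restriction is inner. As $A \subset A_{k_0}' \cap B$, Step 1 follows.

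\emph{Step 2: we may assume that $\theta$ is the identity on $B$.} Take $\varepsilon=1/10$, and choose $k_0$ and $\delta$ as in \eqref{ct inequality} for the automorphism $\theta$ obtained in Step 1. Fix a finite $\varepsilon$-dense set $\Lambda \subset \T$ and put $m=|\Lambda|^{d_{k_0}}$. Choose $k \geq k_0$ such that
\begin{equation} \label{choice of k}
\frac8\delta\Bigl(m\sum_{j \geq k}n_j^{-1/5}\Bigr)^{1/2} \leq \varepsilon^2.
\end{equation}
Let $J=I_k \cup \dots \cup I_r$ for some $r \geq k$, and let $G_J<G$ be the finite group of subsets of $J$. For $i \in I_j \subset J$, put $t_i=n_j^{-3/5}$, so that $\sum_{i \in J}t_i^2 \leq \sum_{j \geq k}n_j^{-1/5}$. Let $\rho$ be the corresponding distance in the coordinates of $J$.

Since $A$ is maximal abelian in $B$, the unitaries $u_T^*\theta(u_T)$ belong to $A$ and form a cocycle. The finite group $G_J$ acts freely on $X$, so the restriction of this cocycle to $G_J$ is a coboundary. Thus there is a measurable function $f : X \to \T$ such that $u_T^*\theta(u_T)$ is the function $x \mapsto f(Tx)\overline{f(x)}$ for all $T \in G_J$.

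Write $x \in X$ as $(x^0,x^1,x^2)$, where $x^0$ consists of the coordinates in $\bigcup_{j<k_0}I_j$, $x^1$ of those in $J$, and $x^2$ of all the others. Consider a transformation
$$g(x^0,x^1,x^2)=(x^0,\pi_{x^2}(x^1),x^2),$$
where $\pi_{x^2}$ is a permutation of $\{\pm1\}^J$ depending measurably on $x^2$. It defines a unitary $v_g=\sum_{T \in G_J}u_T1_{\{x \mid gx=Tx\}}$ in $B_{k_0}$. By \eqref{energy}, $\|[v_g,s]\|_2^2 \leq 2\int\rho(x,gx)\,\mathrm{d}x$. Hence \eqref{ct inequality} gives
\begin{equation} \label{f inequality}
\|f \circ g-f\|_2^2=\|\theta(v_g)-v_g\|_2^2 \leq \varepsilon^2+\frac8\delta\int\rho(x,gx)\,\mathrm{d}x.
\end{equation}

Choose a measurable function $f' : X \to \Lambda$ with $|f-f'| \leq \varepsilon$. For each $x^2$, the function
$$\Phi_{x^2} : x^1 \mapsto \bigl(f'(x^0,x^1,x^2)\bigr)_{x^0}$$
has at most $m$ values, and only finitely many functions $\Phi_{x^2}$ occur. Apply Lemma \ref{transport} to each of them to obtain a random transformation $g$ of the above form. By \eqref{choice of k} and \eqref{f inequality}, we have $\E_g\|f \circ g-f\|_2^2 \leq 2\varepsilon^2$. On the other hand, the independence in Lemma \ref{transport} implies that
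$$\E_g\|f' \circ g-f'\|_2^2=\E_T\|f' \circ T-f'\|_2^2,$$
where $T$ is uniform in $G_J$. Passing from $f$ to $f'$ and back, we obtain
$$\bigl(\E_T\|\theta(u_T)-u_T\|_2^2\bigr)^{1/2}=\bigl(\E_T\|f \circ T-f\|_2^2\bigr)^{1/2} \leq (4+\sqrt2)\varepsilon \leq \frac35.$$

The contraction $w_J=\E_T\,\theta(u_T)u_T^*$ therefore satisfies $\|w_J-1\|_2 \leq 3/5$. It belongs to $A$, and $\theta(u_T)w_J=w_Ju_T$ for all $T \in G_J$. Let $w \in A$ be a weak cluster point of $w_J$ as $r \to \infty$. Then $w \neq 0$ and $\theta(x)w=wx$ for all $x \in B_k$. By Lemma \ref{matrix lemma}, applied inside the factor $B$, the restriction $\theta|_B$ is inner. This proves Step 2.

\emph{Step 3: $\theta$ is the identity.} The sequence $(b_n)$ in \eqref{form} is now central in $B$. Put $\phi(x)=\tau(x^*sxs)$ for $x \in B$. By \eqref{energy}, $\phi$ takes values in $[0,1]$ on $\Ball(B)$, and $\phi(xy)=\phi(x)\phi(y)$ for $x \in \M_{d_k}(\C)$ and $y \in B_k$. Every element of $B$ is approximated by its expectations onto the algebras $\M_{d_k}(\C)$, and $\|b_r-\rE_{B_k}(b_r)\|_2 \to 0$ as $r \to \infty$ for fixed $k$. Hence, for fixed $n$,
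$$\lim_r\bigl(\phi(b_n^*b_r)-\phi(b_n^*)\phi(b_r)\bigr)=0.$$
It follows that
$$\tau(b_nsb_n^*s)=\phi(b_n^*) \geq \lim_r\phi(b_n^*b_r)=\tau\bigl(b_nsb_n^*\,\theta(s)\bigr).$$
Letting $n \to \infty$, we get $\tau(\theta(s)s) \geq 1$, so $\theta(s)=s$. The automorphism $\theta$ also fixes $B$ pointwise, and by \eqref{form} it fixes $B' \cap M$ pointwise. Together with $s$, these two algebras generate $M$. Hence $\theta=\id$.
\end{proof}

\end{document}
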